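\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\def\ni{\noindent}
\def\ok{{\overline k}}
\def\fo{\mathfrak o}
\def\ofo{\overline{\mathfrak o}}
\def\fh{\mathfrak h}
\def\fg{\mathfrak g}
\def\fp{\mathfrak p}
\def\cO{\mathcal O}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\sG{\mathscr G}
\def\sH{\mathscr H}
\def\sS{\mathscr S}
\def\sD{\mathscr D}
\def\osG{\overline{\mathscr G}}
\def\X{{\rm X}}
\def\eop{\hfill$\Box$\medskip}

\begin{document}
\title[Unramified descent over arbitrary residue fields]{Bruhat-Tits theory and unramified descent over arbitrary residue fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the root datum of every quasi-reductive group over a Henselian valued field, of any rank and with any residue field, has a valuation compatible with that of the field. The proof uses no classification of groups. For a discrete valuation we deduce unramified descent for all quasi-reductive groups. We also show that the hypothesis of Prasad's descent theorem, that Bruhat-Tits theory be available over the maximal unramified extension, holds for every connected reductive group.
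\end{abstract}
\maketitle

\ni{\bf Introduction.} Let $k$ be a field with a nontrivial Henselian valuation $\omega$ and residue field $\kappa$. Let $K$ be its maximal unramified extension and $\Gamma={\rm Gal}(K/k)$. For $\omega$ discrete and $G$ a connected reductive $k$-group, Prasad [P2, Thm.\,3.8] proved that the $\Gamma$-fixed points in the building $\cB(G/K)$ form an affine building. He assumes that Bruhat-Tits theory is {\it available} for $G$ over $K$: the building must exist, and so must smooth models of $G$ whose special fibers describe its local structure. This is known when $G_K$ is quasi-split [BrT2, \S4], hence when $\kappa$ is perfect. If $\kappa$ is imperfect, $G$ need not become quasi-split over any tamely ramified extension.

In this paper we remove that hypothesis, and we replace reductive groups by {\it quasi-reductive} groups, a class which contains all pseudo-reductive groups. There are three results. None of them restricts $\kappa$, or asks that $k$ be complete or that its valuation ring be excellent.
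\smallskip

(A) {\em For $\omega$ of arbitrary rank and $G$ quasi-reductive, the root datum of $G(k)$ has a valuation compatible with $\omega$. If $\omega$ is real valued, this gives a building $\cB(G/k)$} (Theorems 3.1 and 3.3).

(B) {\em For $\omega$ discrete and $G$ quasi-reductive, $\cB(G/K)^\Gamma$ is a thick affine building, namely $\cB(G/k)$. Its apartments and facets are as described in} [P2, Thm.\,3.8] (Theorem 4.6).

(C) {\em For $\omega$ discrete, Bruhat-Tits theory is available over $K$ for every connected reductive group} (Theorem 5.4).
\smallskip

The closest earlier results are the following. For reductive groups over a complete field with a real valuation, the existence of the building was conjectured by Tits [T2]. The proof was completed by M\"uhlherr, Struyve and Van Maldeghem [MSV], [St], by going through the classification. Together with Rousseau's thesis [Rou, Prop.\,5.1.1], this gives the equality $\cB(G/K)^\Gamma=\cB(G/k)$ for reductive $G$; see also Zidani [Z]. What (C) adds for these groups is the theory of the group schemes. For quasi-reductive groups, the building was constructed by Solleveld [So] over local fields. Louren\c co [L] constructed it, and carried out unramified descent, when the valuation ring is discrete and excellent and $\kappa$ is {\it perfect}. Both use the classification of pseudo-reductive groups. For valuations of higher rank, H\'ebert, Izquierdo and Loisel [HIL] treat {\it quasi-split} reductive groups.

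The proof of (A) occupies \S\S1--3. We compare the candidate valuation of a root group with a filtration that comes from an algebraic closure of $k$. The difference turns out to be a symmetric function of three points of a flag variety of relative rank one, and this forces the ultrametric inequality. Geometrically, certain triangles are equilateral. Equilateral triangles, and the choice of the largest among four, are used by Struyve [St, \S3] for the Tits diagrams of ``minimal angle $\pi/3$''. The new point is a computation with block matrices (Proposition 2.2) which gives the symmetry for all groups at once. We prove (B) in \S4, using Prasad's method of lifting tori, and (C) in \S5.

Valuations of root data are understood as in [T2], [R, Ch.\,10] and [P2, 5.9], where the commutator axiom concerns linearly independent roots. The definition in [BrT1] also bounds commutators within one root group. We prove that bound except for components of type $BC_1$, where we neither claim nor need it. For valuations of higher rank we construct the valuation of the root datum only; we do not treat $\Lambda$-buildings or descent.
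\bigskip

\ni{\bf 1. Preliminaries}
\medskip

We denote by $\fo$ and $\ofo$ the valuation rings of $k$ and of an algebraic closure $\ok$. The value group $\Lambda=\omega(\ok^\times)$ is an ordered $\mathbb Q$-vector space. We write $[g,h]=ghg^{-1}h^{-1}$.
\medskip

\ni{\bf 1.1. The root datum.} Throughout, $G$ is a quasi-reductive $k$-group. That is, $G$ is smooth, connected and affine, and has no nontrivial $k$-split smooth connected unipotent normal subgroup. This class is stable under separable field extensions and under passage to centralizers of tori. Let $S$ be a maximal $k$-split torus of $G$, with centralizer $Z$, normalizer $N$ and root system $\Phi$. The letters $a,b,c$ denote {\it nondivisible} roots. The root group $U_a$ contains $U_{2a}$, which is trivial if $2a\notin\Phi$.

The groups $Z(k)$ and $U_a(k)$ form a generating root datum of $G(k)$ in the sense of [BrT1, 6.1.1]; see [CGP, \S C.2, especially Remark C.2.28]. So we have the usual commutation relations and Bruhat decompositions, and $N(k)/Z(k)$ is the Weyl group $W$ of $\Phi$. For $1\neq u\in U_a(k)$ there are unique $u',u''\in U_{-a}(k)$ such that $m(u):=u'uu''$ lies in $N(k)$. The element $m=m(u)$ induces the reflection $r_a$, and the multiplication map $U_{-a}\times mZ\times U_{-a}\to G$ is an immersion. Moreover,
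\begin{equation}
m=uu''(m^{-1}u'm)=(mu''m^{-1})u'u,
\end{equation}
so $m(u')=m(u'')=m(u)$.
\medskip

The next lemma is the only place in \S\S1--2 where the Henselian property is used. Its proof comes from [P1].
\medskip

\ni{\bf Lemma 1.2.} {\em For $g\in G(k)$ there are a $k$-split torus $S'\subset G$ and an element $\nu_g\in\X_*(S')\otimes\Lambda$ with the following property. In any representation of $G_\ok$, and for any $t\in\Lambda$, the sum of the generalized eigenspaces of $g$ for the eigenvalues of valuation $-t$ is the sum of the weight spaces of $S'$ for the weights $\chi$ with $\chi(\nu_g)=t$.}
\medskip

\ni{\it Proof.} We may replace $g$ by its semi-simple part in characteristic zero, and by a power in positive characteristic. So we assume $g$ semi-simple. It is then a central element of its connected centralizer, and hence lies in a $k$-torus $T$ [Bo, 9.1, 11.10, 18.2]. As $\omega$ has only one extension to $\ok$, the homomorphism $\chi\mapsto-\omega(\chi(g))$ from $\X^*(T_\ok)$ to $\Lambda$ is Galois invariant. It is therefore an element of $\X_*(S')\otimes\Lambda$, where $S'$ is the maximal $k$-split subtorus of $T$. \eop

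We call $g$ {\it elliptic} if $\nu_g=0$, that is, if its eigenvalues in a faithful representation are units.
\medskip

\ni{\bf 1.3. The affine functions $\psi_u$.} Let $V=\X_*(S)\otimes\Lambda$. The lemma, applied to $Z$, gives a map $\nu:Z(k)\to V$, $z\mapsto\nu_z$. Taking determinants on the weight spaces of $S$, we see that $\nu$ is a homomorphism. Since $W$ is finite and $V$ is a $\mathbb Q$-vector space, ${\rm H}^1(W,V)={\rm H}^2(W,V)=0$. So, as in [T1, 1.2], there is an affine space $A$ under $V$, unique up to isomorphism, on which $N(k)$ acts with the natural linear parts and $Z(k)$ acts through $\nu$. We extend this action to $S(\ok)N(k)$ by letting $s\in S(\ok)$ act by the translation $\nu(s)$, where $\chi(\nu(s))=-\omega(\chi(s))$. Then $S(\ok)$ is transitive on $A$. We fix a point $x_0\in A$.

Let $1\ne u\in U_a(k)$, and let $S_a$ be the maximal subtorus of $\ker a$. The vector $\nu(m(u)^2)$ is fixed by $r_a$, so it lies in $\X_*(S_a)\otimes\Lambda$. It is zero, because $m(u)$ has determinant $1$ on each weight space of $S_a$ in a faithful representation. Hence $m(u)$ acts as a reflection:
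$$m(u)\,x=x-\psi_u(x)a^\vee ,$$
where $\psi_u$ is an affine function on $A$ with gradient $a$. We put $\psi_1=\infty$. From 1.1 we obtain
\begin{equation}
\psi_{u^{-1}}=\psi_u,\qquad \psi_{u'}=\psi_{u''}=-\psi_u,\qquad \psi_{nun^{-1}}(nx)=\psi_u(x).
\end{equation}
The last equality holds for every $n\in S(\ok)N(k)$ such that $nun^{-1}$ is $k$-rational, since then $m(nun^{-1})=nm(u)n^{-1}$.
\medskip

\ni{\bf 1.4. Two theorems from algebra.} The first is Shirshov's theorem [Row, \S4.2], in the following form. {\em Let $R$ be a subring of a field $F$. If all the monomials in finitely many elements of ${\rm M}_n(F)$ are integral over $R$, then the $R$-algebra generated by these elements is a finite $R$-module.} So if $R$ is a valuation ring of $F$, a finitely generated subgroup of ${\rm GL}_n(F)$ all of whose eigenvalues are units stabilizes an $R$-lattice.

The second is Robinson's theorem [Rob]. {\em Two algebraically closed nontrivially valued fields with the same characteristic and the same residue characteristic satisfy the same first-order sentences.}
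\medskip

Let $H$ be the quotient of $G_\ok$ by its unipotent radical. It is a reductive $\ok$-group which contains $S_\ok$. We use the same letter for an element of $G(\ok)$ and for its image in $H(\ok)$.
\medskip

\ni{\bf Proposition 1.5.} {\em Let $N_0$ be a finitely generated subgroup of $N(k)$. There are split reductive $\ofo$-models $\sH_x$ of $H$, for $x\in A$, each having a split maximal torus whose generic fiber contains $S$, such that the groups $H_x=\sH_x(\ofo)$ satisfy the following. For $n\in S(\ok)N_0$ we have $nH_xn^{-1}=H_{nx}$, and if $nx=x$ then $n\in H_x$.}
\medskip

\ni{\it Proof.} We choose a split form of $H$ over $\mathbb Z$ whose split maximal torus $T$ contains $S$, and a faithful representation of it. Let $L$ be the centralizer of $S$ in $H$. We claim that for every algebraically closed nontrivially valued field $F$, with valuation ring $R$, the following holds.
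\smallskip

$(*)$ {\em If $h_1,\dots,h_r\in H(F)$ normalize $S$ and stabilize a common $R$-lattice, then there is $g\in L(F)$ with $g^{-1}h_ig\in H(R)$ for all $i$.}
\smallskip

\ni For given $r$ this is a first-order sentence. So by 1.4 we may assume that $F$ is spherically complete with value group $\mathbb R$. The enlarged buildings of the split groups $H$ and $L$ over $F$ are then complete [BrT1, \S7.5]. The second is a convex subset of the first [BrT1, \S7.6], and is stable under the normalizer of $S$. The $h_i$ generate a bounded group, which therefore fixes a point of the building of $L$ [BrT1, 3.2.4]. As the value group is $\mathbb R$, the group $T(F)$ is transitive on its apartment, so $L(F)$ is transitive on this building. The stabilizer of the origin in $H(F)$ is $H(R)$, and $(*)$ follows.

Now write the generators of $N_0$ as $s_ih_i$, with $s_i\in S(\ok)$ and $h_ix_0=x_0$. Each element of the group $\Delta$ generated by the $h_i$ has a power of the form $sz$, with $s\in S(\ok)$, $z\in Z(k)$ and $\nu(s)+\nu(z)=0$. By Lemma 1.2, its eigenvalues are units. So $\Delta$ stabilizes a lattice (1.4), and $(*)$ provides an element $g\in L(\ok)$. Let $\sH_{x_0}$ be the conjugate of $H_{\ofo}$ by $g$. The group $H_{x_0}$ contains $S(\ofo)\Delta$, which is the stabilizer of $x_0$ in $S(\ok)N_0=S(\ok)\Delta$. It remains to put $\sH_{sx_0}=s\sH_{x_0}s^{-1}$ for $s\in S(\ok)$. \eop
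\medskip

\ni{\bf 2. Four basic propositions}
\medskip

\ni{\bf 2.1. The defect.} Suppose that $N_0$ and the models $\sH_x$ have been chosen as in Proposition 1.5. Let $1\ne u\in U_a(k)$. The image of $u$ in $H$ is nontrivial. For otherwise the image of $m(u)$ would lie in a unipotent group normalized by $S$, and so would centralize $S$.

In terms of Chevalley coordinates of $\sH_x$, write this image as $\prod x_\alpha(t_\alpha)$. Here $\alpha$ runs over the roots of $H$ whose restriction to $S$ is $i(\alpha)a$, with $i(\alpha)\in\{1,2\}$. Put
$$\theta_u(x)=\min_\alpha\ \omega(t_\alpha)/i(\alpha),\qquad \theta_1=\infty .$$
Conjugating by $S(\ok)$, we see that $\theta_u$ is the affine function with gradient $a$ such that $u\in H_x$ if and only if $\theta_u(x)\geqslant0$. Since the $H_x$ are groups,
\begin{equation}
\theta_{u^{-1}}=\theta_u,\qquad\theta_{uv}\geqslant\min(\theta_u,\theta_v).
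\end{equation}
We call the constant $\delta(u)=\psi_u-\theta_u\in\Lambda$ the {\it defect} of $u$. It does not change if $u$ is inverted or is conjugated by an element of $N_0$.
\medskip

\ni{\bf Proposition 2.2.} {\em If $m(u)\in N_0$, then $\delta(u)=\delta(u')=\delta(u'')\geqslant0$. If moreover $2a\notin\Phi$, then $\delta(u)=0$.}
\medskip

\ni{\it Proof.} Denote the three defects by $\delta,\delta',\delta''$, and choose $x$ with $\psi_u(x)=0$. Then $m=m(u)$ lies in $H_x$, and $\theta_u,\theta_{u'},\theta_{u''}$ take the values $-\delta,-\delta',-\delta''$ at $x$.

The Lie algebra of the centralizer of $S_a$ in $H$ is $\bigoplus_{i=-2}^2\fh_i$, where $\fh_i$ has weight $ia$. For $g$ in this centralizer, let $g_{ij}:\fh_j\to\fh_i$ be the blocks of ${\rm Ad}(g)$. Let $\omega(g_{ij})$ be the least valuation of an entry of $g_{ij}$, with respect to bases of the lattices defined by $\sH_x$.

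We first show that
\begin{equation}
\omega(u_{ij})\geqslant-(i-j)\delta,\ \text{ with equality for $(i,j)=(1,-1)$ or for $(2,-2)$.}
\end{equation}
Conjugation by $s\in S(\ok)$ multiplies $u_{ij}$ by $a(s)^{i-j}$. Take $s$ with $\omega(a(s))=\delta$. Then $sus^{-1}$ lies in $H_x$, which gives the inequality. Its reduction $\bar u=\prod x_\alpha(\bar t_\alpha)$ is nontrivial. Among the roots $\beta$ with $\bar t_\beta\neq0$, choose one, $\alpha$, which spans an extremal ray of the cone they generate. Since the root system of $H$ is reduced, the only way to write $2\alpha$ as a sum of such roots is $\alpha+\alpha$. Hence the coefficient of the root vector $X_\alpha$ in ${\rm Ad}(\bar u)X_{-\alpha}$ is $\pm\bar t_\alpha^{\,2}\neq0$. So $\bar u_{i,-i}\ne0$ for $i=i(\alpha)$, and (4) is proved.

Now we use the equality $u=u'^{-1}mu''^{-1}$. The element $m$ carries the lattice of $\fh_i$ onto that of $\fh_{-i}$, while $u'$ and $u''$ are unipotent and lower the weights. Therefore
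\begin{equation}
u_{2,-2}=m_{2,-2},\qquad u_{1,-1}=m_{1,-1}+(u'^{-1})_{1,2}\;m_{2,-2}\;(u''^{-1})_{-2,-1}.
\end{equation}
If $i$ is the largest index with $\fh_i\ne0$, then $u_{i,-i}=m_{i,-i}$, so $\omega(u_{i,-i})=0$ and $\delta\geqslant0$ by (4). In the same way $\delta',\delta''\geqslant0$. If $2a\notin\Phi$, then $\fh_2=0$, and the equality in (4) gives $\delta=0$.

In general, the inequality in (4) for $u'^{-1}$ and $u''^{-1}$, together with (5), shows that $\omega(u_{1,-1})\geqslant-\delta'-\delta''$. Also $\omega(u_{2,-2})\geqslant0$. Whichever block gives equality in (4), we obtain
$$2\delta\leqslant\delta'+\delta''.$$
Applying this to the two factorizations in (1), we get $2\delta''\leqslant\delta+\delta'$ and $2\delta'\leqslant\delta''+\delta$. So the largest of the three defects is at most the average of the other two, and all three are equal. \eop

\ni{\bf 2.3. Cross-ratios.} Fix $a$, and fix $n_0\in N(k)$ of the form $m(u_0)$ with $u_0\in U_a(k)$. Let $M$ be the group generated by $Z(k)$ and $U_{\pm a}(k)$. Put $P=Z(k)U_a(k)$ and $E=M/P$. The group $U_a(k)$ is simply transitive on $E-\{P\}$, and the stabilizer of the pair $(P,n_0P)$ is $Z(k)$.

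Any $g\in M-P$ lies in $U_a(k)nU_a(k)$ for a unique $n\in n_0Z(k)$. Put $\ell(g)=a(nx_0-x_0)$. In the coordinate $t=a(x-x_0)$, both $n$ and $n^{-1}$ act by $t\mapsto\ell(g)-t$. So $\ell(g^{-1})=\ell(g)$. Also $\ell(zug)=\ell(g)+a(\nu(z))$ for $zu\in P$. Thus
$$\langle g,h\rangle:=\ell(g^{-1}h)\qquad(gP\neq hP)$$
is symmetric, and when $g$ is changed within $gP$ it changes by a constant independent of $h$. For four distinct points $\xi_i=g_iP$ of $E$, consider the three sums
$$\Sigma_{ij|lm}=\langle g_i,g_j\rangle+\langle g_l,g_m\rangle,\qquad\{i,j,l,m\}=\{1,2,3,4\}.$$
Up to a common additive constant, they depend only on the $M$-orbit of the quadruple.

For $1\ne w\in U_{-a}(k)$ we have $\ell(w)=\ell(m(w))=2\psi_w(x_0)$. Hence, for $u\neq v$ in $U_a(k)$, we have $\langle1,un_0\rangle=\ell(n_0)$ and $\langle un_0,vn_0\rangle=2\psi_{u^{-1}v}(n_0x_0)$. So for the quadruple $(P,n_0P,un_0P,vn_0P)$, up to a common constant,
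\begin{equation}
(\Sigma_{14|23},\ \Sigma_{13|24},\ \Sigma_{12|34})=2\,(\psi_u,\ \psi_v,\ \psi_{u^{-1}v})(n_0x_0).
\end{equation}

\ni{\bf Proposition 2.4.} {\em For $u,v\in U_a(k)$ we have $\psi_{uv}\geqslant\min(\psi_u,\psi_v)$.}
\medskip

\ni{\it Proof.} By (2) and (6), it suffices to show that for four distinct points $\xi_1,\dots,\xi_4$, each of the three sums is at least the minimum of the other two.

For $i\ne j$ choose $g_{ij}\in M$ carrying $(P,n_0P)$ to $(\xi_i,\xi_j)$. For $l\ne i,j$ define $u_{ijl}\in U_a(k)-\{1\}$ by $\xi_l=g_{ij}u_{ijl}n_0P$. These elements are related in two ways.

(a) We have $g_{il}=g_{ij}u_{ijl}z$ for some $z\in Z(k)$. So $u_{ilj}=z^{-1}u_{ijl}^{-1}z$, and $u_{ilm}=z^{-1}u_{ijl}^{-1}u_{ijm}z$ for the fourth index $m$.

(b) We have $g_{ji}=g_{ij}n$ for some $n\in n_0Z(k)$. Since $un_0P=u'^{-1}P$ for every $u\ne1$, it follows that $nu_{jil}n^{-1}=(u'_{ijl})^{-1}$.

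Let $N_0$ be generated by the finitely many elements $z$ and $n$ which occur here and by the $m(u_{ijl})$. Define defects with respect to $N_0$. By (a), (b) and Proposition 2.2, $\delta(u_{ijl})$ depends only on the set $\{i,j,l\}$. We number the points so that it is largest for $\{1,2,3\}$, and call this largest value $\delta$.

Let $\{i,j,l\}=\{1,2,3\}$, $u=u_{ijl}$ and $v=u_{ij4}$. The defect of $u$ is $\delta$. The defect of $v$ is at most $\delta$, and by (a) so is that of $u^{-1}v$. By (3),
$$\psi_u=\theta_u+\delta\geqslant\min(\theta_v,\theta_{u^{-1}v})+\delta\geqslant\min(\psi_v,\psi_{u^{-1}v}).$$
According to (6), this says that $\Sigma_{i4|jl}$ is at least the minimum of the other two sums. As $i$ can be any of $1,2,3$, we are done. \eop

Let $a,b$ be linearly independent, $u\in U_a(k)$ and $v\in U_b(k)$. Then $[u,v]=\prod w_c$ with unique $w_c\in U_c(k)$, where $c$ runs in angular order over the nondivisible roots $pa+qb$ with $p,q$ positive rational numbers.
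\medskip

\ni{\bf Proposition 2.5.} {\em For $c=pa+qb$ as above, $\psi_{w_c}\geqslant p\psi_u+q\psi_v$.}
\medskip

\ni{\it Proof.} We may assume that $u,v\ne1$. Suppose first that $2a,2b\notin\Phi$. Let $N_0$ be generated by $m(u)$, $m(v)$ and the $m(w_c)$ for $w_c\neq1$. Choose $x$ with $\psi_u(x)=\psi_v(x)=0$. By Proposition 2.2, $u$ and $v$ lie in $H_x$, and hence so does $\prod w_c$. The product of the positive root groups of $\sH_x$, in any order, maps to $\sH_x$ by a closed immersion. So each $w_c$ lies in $H_x$, and $\psi_{w_c}(x)\geqslant\theta_{w_c}(x)\geqslant0$. This is the required inequality.

In the remaining case we may assume, by symmetry, that $2a\in\Phi$. If $U_a$ and $U_b$ do not commute, the roots in the plane of $a$ and $b$ form a system of type $BC_2$. We can choose coordinates so that $a=a_1$ and $b$ is $a_3$ or $a_4$, where
$$a_1=e_1,\qquad a_2=e_1+e_2,\qquad a_3=e_2,\qquad a_4=e_2-e_1 .$$
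Write $U_i=U_{a_i}(k)$. The group $U_2$ commutes with $U_1$, $U_2$ and $U_3$. For $u\in U_1$ and $y\in U_4$, write
$$uyu^{-1}=f(u,y)\,h(u,y)\,y,\qquad f(u,y)\in U_2,\quad h(u,y)\in U_3 .$$
Conjugating by $t\in U_1$ and then by $u$, we find
\begin{equation}
f(ut,y)=f(t,y)\,f(u,y)\,[u,h(t,y)].
\end{equation}
For $u,y\ne1$ we have the standard identities (cf.\,[TW, Ch.\,6])
\begin{equation}
f(u,y)=m(u)\,y\,m(u)^{-1},\qquad h(u,y)=m(y)\,u^{-1}m(y)^{-1}.
\end{equation}
Indeed, $u''$ commutes with $y$. So $uyu^{-1}$ is the conjugate of $f_0=m(u)ym(u)^{-1}\in U_2$ by $u'^{-1}$, and lies in $f_0U_3U_4$. Likewise $y''$ commutes with $u$. So $yu^{-1}y^{-1}=u^{-1}f(u,y)h(u,y)$ is the conjugate of $h_0=m(y)u^{-1}m(y)^{-1}\in U_3$ by $y'^{-1}$, and lies in $U_1U_2h_0$. From (8) and (2) we get
\begin{equation}
\psi_{f(u,y)}=2\psi_u+\psi_y,\qquad\psi_{h(u,y)}=\psi_u+\psi_y .
\end{equation}
This settles the case $b=a_4$.

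Finally let $v\in U_3$, and suppose that $w=[u,v]\in U_2$ is nontrivial. By (8) we can choose $y\ne1$ with $f(u,y)=w^{-1}$, and then $t\ne1$ with $h(t,y)=v$. Now (7) reads $f(ut,y)=f(t,y)\neq1$. So $ut\ne1$, and $\psi_{ut}=\psi_t$ by (9). Proposition 2.4 then gives $\psi_u\geqslant\psi_t$. Hence
$$\psi_w=2\psi_u+\psi_y\geqslant\psi_u+\psi_t+\psi_y=\psi_u+\psi_v.$$
This settles the case $b=a_3$. \eop

\ni{\bf Proposition 2.6.} {\em Suppose that the irreducible component of $\Phi$ containing $a$ is not of type $BC_1$. Then $2\psi_{[u,v]}\geqslant\psi_u+\psi_v$ for $u,v\in U_a(k)$.}
\medskip

\ni{\it Proof.} If $2a\notin\Phi$, then $U_a$ is commutative. Otherwise we may take $a=a_3$ in the preceding notation, and $u,v\neq1$. Choose $1\ne y\in U_4$, and $t\in U_1$ with $h(t,y)=v$. Put $s=[u,t^{-1}]\in U_2$. The element $u$ commutes with $y$ and with $U_2$, and $[u,v]\in U_{2a}(k)$ commutes with $U_1$ and $U_2$. So
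$$ysy^{-1}=[u,\,t^{-1}f(t,y)v]=s\,[u,v].$$
Thus $[u,v]=[s^{-1},y]$. Using Proposition 2.5 twice, and then (9), we get
$$2\psi_{[u,v]}\geqslant\psi_s+\psi_y\geqslant\psi_u+\psi_t+\psi_y=\psi_u+\psi_v,$$
as required. \eop
\medskip

\ni{\bf 3. Valuation of the root datum and the building}
\medskip

For $u\in U_a(k)$ put $\varphi_a(u)=\psi_u(x_0)$. If $2a\in\Phi$, put $\varphi_{2a}=2\varphi_a$ on $U_{2a}(k)$. For any $\alpha\in\Phi$, let $U_{\alpha,t}$ be the set where $\varphi_\alpha\geqslant t$. The following theorem restates (2) and Propositions 2.4--2.6.
\medskip

\ni{\bf Theorem 3.1.} {\em Let $G$ be a quasi-reductive group over a field $k$ with a nontrivial Henselian valuation $\omega$ of arbitrary rank. Then $(\varphi_\alpha)_{\alpha\in\Phi}$ is a valuation of the root datum of $G(k)$ compatible with $\omega$. That is:

{\rm(i)} The $U_{\alpha,t}$ are subgroups, and $\varphi_\alpha(u)=\infty$ only for $u=1$.

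{\rm(ii)} For linearly independent $\alpha,\beta\in\Phi$, the commutator group $[U_{\alpha,s},U_{\beta,t}]$ lies in the group generated by the $U_{p\alpha+q\beta,\,ps+qt}$, for positive integers $p,q$ with $p\alpha+q\beta\in\Phi$.

{\rm(iii)} For $u\ne1$ we have $\varphi_{-\alpha}(u')=\varphi_{-\alpha}(u'')=-\varphi_\alpha(u)$. For $n\in N(k)$, the difference $\varphi_{n\alpha}(nun^{-1})-\varphi_\alpha(u)$ is independent of $u$, and it equals $\omega(\alpha(n))$ if $n\in S(k)$.

Moreover, {\rm(ii)} also holds for $\alpha=\beta$ outside the components of type $BC_1$.}
\medskip

\ni{\bf 3.2. Construction of the building.} Assume now that $\omega$ is real valued. Let $\cA$ be the affine space obtained from $A$ by extending scalars to $\mathbb R$ and dividing by the common kernel of the roots. We give it the $W$-invariant scalar product
$$(v,v')=\sum_{\alpha\in\Phi}\dim(\fg_\alpha)\,\alpha(v)\alpha(v'),$$
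where $\fg$ is the Lie algebra of $G$. For $x\in\cA$ put $U_{a,x}=\{u\in U_a(k)\mid\psi_u(x)\geqslant0\}$, and let $U_x$ be the group generated by the $U_{a,x}$. The {\it walls} of $\cA$ are the zero sets of the $\psi_u$.

The space $\cA$ is a product of factors $\cA_\Psi$ indexed by the irreducible components $\Psi$ of $\Phi$. Let $Z_\Psi$ be generated by $Z(k)$ and the root groups of the other components. The latter commute with the root groups of $\Psi$. So $Z_\Psi$ and the root groups of $\Psi$ form a generating root datum of type $\Psi$ in $G(k)$. If $\Psi$ has rank at least $2$, then by Theorem 3.1 all the axioms of [BrT1, 6.2.1] hold for it. We let $\cB_\Psi$ be the building of [BrT1, \S7.4].

If $\Psi$ has rank $1$ and contains $a$, let $\cB_\Psi$ be the quotient of $U_a(k)\times\cA_\Psi$ in which $(u,x)$ and $(v,x)$ are identified when $\psi_{u^{-1}v}(x)\geqslant0$. By Proposition 2.4 this is an $\mathbb R$-tree. Its lines $\{u\}\times\cA_\Psi$ have one end in common, which we label $P$. We label their other ends $un_0P$. Thus the tree is the union of the lines joining the points of $E$. Such a tree is determined, up to a unique isometry, by the signed lengths of the overlaps of these lines (see [T2] or [R, Ch.\,10]). By 2.3 these lengths are the halves of the differences of the sums $\Sigma_{ij|lm}$. They are invariant, so the action of $G(k)$ on $E=G(k)/Z_\Psi U_a(k)$ extends to the tree.

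The resulting action of $N(k)$ on the line $\{1\}\times\cA_\Psi$ is the given one. Indeed, the branch point of $(P,n_0P,un_0P)$ is the zero of $\psi_u$. An element $n\in n_0Z(k)$ exchanges $P$ and $n_0P$, and carries $un_0P$ to $w'^{-1}n_0P$, where $w=nun^{-1}$. By (2), the zero of $\psi_{w'}$ is the image under $n$ of the zero of $\psi_u$.

We define $\cB(G/k)=\prod_\Psi\cB_\Psi$.
\medskip

\ni{\bf Theorem 3.3.} {\em $\cB(G/k)$ is a Euclidean building on which $G(k)$ acts by isometries.

{\rm(i)} Its apartments are the translates of $\cA$, and any two facets lie in an apartment. The stabilizer of $\cA$ is $N(k)$, so apartments correspond bijectively to maximal $k$-split tori.

{\rm(ii)} A product $\prod u_a$, taken over a positive system with $u_a\in U_a(k)$, fixes $x\in\cA$ if and only if $u_a\in U_{a,x}$ for all $a$.

{\rm(iii)} $U_x$ is transitive on the apartments containing $x$.

{\rm(iv)} If $\omega$ is discrete, the building is a thick polysimplicial complex and is complete. The group generated by the root groups is then transitive on the pairs formed by an apartment and a chamber in it.}
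\medskip

\ni{\it Proof.} We may treat each factor separately. In rank at least $2$, see [BrT1, 6.4.9, 7.1.8 and \S7.4], and [BrT1, \S6.5, 2.5.12] for (iv). For a tree, (i) and (ii) are clear from the construction. For (iii), note that $U_{\pm a,x}$ is transitive on the ends whose direction at $x$ is not $\pm a^\vee$. So one end of a line through $x$ can be moved to $P$ by $U_{-a,x}$, and then the other can be moved to $n_0P$ by $U_{a,x}$. If $\omega$ is discrete, then $\nu(Z(k))$ is a lattice, so the walls are locally finite. They are the branch points on $\cA$, and the $m(u)$ act as the reflections in them. This gives (iv). \eop

Two consequences will be used often. If $x$ and $gx$ lie in $\cA$, then (iii) applied to $g^{-1}\cA$ shows that $g\in N(k)U_x$. Using (i) as well, we get $G(k)=U_xN(k)U_x$. Next, by (i) and (iii), a point fixed by $U_x$ lies in $\cA$. So if $\omega$ is discrete, (ii) shows that {\em the fixed point set of $U_x$ is the closure of the facet of $x$.}

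For $\lambda\in\X_*(S)$, let $\fg_j$ be the weight spaces of $\lambda$ in $\fg$. Define a character of $Z_G(\lambda)$ by $\chi_\lambda(h)=\prod_j\det({\rm Ad}\,h\,|\,\fg_j)^j$. Its restriction to $S$ is the linear form $(\,\cdot\,,\lambda)$. We also use the Busemann function
$$b_\lambda(y)=\lim_{t\to\infty}\big(t|\lambda|^2-|\lambda|\,d(y,x_0+t\lambda)\big)$$
on the building. On $\cA$ it equals $(y-x_0,\lambda)$.
\medskip

\ni{\bf Lemma 3.4.} {\em For $h\in Z_G(\lambda)(k)$ we have $b_\lambda(hy)=b_\lambda(y)-\omega(\chi_\lambda(h))$.}
\medskip

\ni{\it Proof.} The group is generated by $Z(k)$ and the $U_a(k)$ with $a(\lambda)=0$. These fix the point at infinity of the ray $x_0+t\lambda$, so each of their elements changes $b_\lambda$ by a constant. For $z\in Z(k)$ the constant is $(\nu(z),\lambda)=-\omega(\chi_\lambda(z))$. An element of a root group fixes a point and is killed by $\chi_\lambda$, so the formula holds for it too. \eop

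\ni{\em From now on the valuation $\omega$ is discrete.}
\medskip

Let $G(k)^\natural$ be the subgroup of $G(k)$ on which all $k$-rational characters take unit values. For a nonempty bounded subset $\Omega$ of an apartment, let $G(k)^\Omega$ be its pointwise stabilizer in $G(k)^\natural$.
\medskip

\ni{\bf Proposition 3.5.} {\em The group $G(k)^\Omega$ is Zariski-dense in $G$ and consists of elliptic elements. If $x$ is a vertex, $G(k)^x$ is maximal among the subgroups of $G(k)$ consisting of elliptic elements.}
\medskip

\ni{\it Proof.} We may assume that $\Omega\subset\cA$. Since $k$ is Henselian, the $k$-points of a smooth connected group are Zariski-dense. The subgroup $\ker\nu$ of $G(k)^\Omega$ contains $S(\fo)$, and $S(k)\ker\nu$ has finite index in $Z(k)$. So the Zariski closure of $G(k)^\Omega$ contains $Z$. For each $a$ it contains some $U_{a,y}$, and therefore all its $S(k)$-conjugates, whose union is $U_a(k)$. So the closure is $G$.

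Let $g\in G(k)^\natural$ fix a point. Write $\nu_g=\lambda/e$, with $\lambda$ a $k$-rational cocharacter and $e>0$. By Lemma 1.2, $g$ commutes with $\lambda$. After a conjugation we may assume that $\lambda\in\X_*(S)$. Then $-\omega(\chi_\lambda(g))=|\lambda|^2/e$, and this vanishes by Lemma 3.4. So all roots kill $\lambda$, and $\lambda$ is central in $G$. The determinants on its weight spaces in a faithful representation are then $k$-rational characters of $G$. They take unit values at $g$, so $\lambda=0$.

Finally, let $x\in\cA$ be a vertex and let $Q\supset G(k)^x$ consist of elliptic elements. Then $Q\subset G(k)^\natural$ and $Q=U_x(Q\cap N(k))U_x$. As $Q\cap Z(k)\subset\ker\nu$, the group $Q\cap N(k)$ acts on $\cA$ through a finite quotient. So the orbit $Qx$ is bounded, and $Q$ fixes a point [BrT1, 3.2.4]. The only point fixed by $U_x$ is $x$. \eop
\medskip

\ni{\bf 4. Unramified descent}
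\medskip

\ni{\bf 4.1. The Galois action.} Let $\cO$ be the valuation ring of $K$; its residue field is the separable closure $\kappa_s$ of $\kappa$. We apply \S3 to $G_K$. By transport of structure, each $\gamma\in\Gamma$ defines a polysimplicial isometry of $\cB(G/K)$ with $\gamma(gx)=\gamma(g)\gamma(x)$. This property determines the isometry, since a vertex is the only point fixed by its stabilizer. So we have an action of $\Gamma$.

Its orbits are finite. Indeed, given an apartment, an open subgroup of $\Gamma$ preserves the corresponding torus, and fixes its characters and a nontrivial element of each root group. This subgroup acts on the apartment by translations and preserves a wall in every direction, so it acts trivially. We put
$$Y=\cB(G/K)^\Gamma .$$
It is a nonempty closed convex set, stable under $G(k)$.

We recall three facts about integral models.
\smallskip

(M1) A $K$-morphism from the generic fiber of a smooth $\cO$-scheme to that of an affine $\cO$-scheme extends over $\cO$ if it carries $\cO$-points to $\cO$-points [BrT2, \S1.7]. So a smooth affine model of $G_K$ is determined by its $\cO$-points, and it descends to $\fo$ if these are $\Gamma$-stable [P2, 1.13].

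(M2) A flat affine $\cO$-group scheme of finite type with smooth generic fiber has a {\it smoothening}: a smooth affine group scheme mapping to it, with the same generic fiber and the same $\cO$-points [BLR, \S7.1, Thm.\,5].

(M3) In a smooth affine group scheme over $\fo$ or $\cO$, every torus of the special fiber lifts to a closed torus. If a rational point of the special fiber conjugates the reductions of two closed tori, it lifts to an integral point which conjugates the tori [P2, Prop.\,2.1].
\smallskip

For a nonempty bounded subset $\Omega$ of an apartment of $\cB(G/K)$, let $\Omega^*$ be the finite set of vertices of the facets that meet $\Omega$. We do not assume that $G(K)^{\Omega^*}$ is bounded. The next proposition provides enough models without this.
\medskip

\ni{\bf Proposition 4.2.} {\em Let $\Omega$ lie in the apartment of a maximal $K$-split torus $S_1$. There is a smooth affine $\cO$-model $\sG$ of $G_K$ with $\sG(\cO)\subset G(K)^{\Omega^*}$, in which $S_1$ extends to a closed torus whose special fiber is a maximal torus. If $\Omega$ is $\Gamma$-stable, $\sG$ can be chosen to descend to $\fo$. If $G$ is reductive, it can be chosen with $\sG(\cO)=G(K)^{\Omega^*}$.}
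\medskip

\ni{\it Proof.} Embed $G$ in ${\rm GL}_n$ over $k$. Choose a finite subset $X=X^{-1}$ of $G(K)^{\Omega^*}$ whose $K$-span in ${\rm M}_n(K)$ contains $G(K)$ and whose $\cO$-span contains $S_1(\cO)$. This is possible since $G(K)^{\Omega^*}$ is Zariski-dense and $S_1(\cO)$ is bounded. If $\Omega$ is $\Gamma$-stable, we take $X$ to be $\Gamma$-stable. If $G$ is reductive, a Zariski-dense subgroup consisting of elliptic elements is bounded [P2, Lemma 1.4]. In that case we take $X$ so large that its $\cO$-span contains $G(K)^{\Omega^*}$.

By Proposition 3.5 and 1.4, the $\cO$-algebra $R$ generated by $X$ is a finite $\cO$-module. The group $G_K$ acts faithfully on $R\otimes K$ by left multiplication. Let $\sG$ be the smoothening of its closure in ${\rm GL}(R)$. Then $\sG(\cO)=G(K)\cap R^\times$.

For $x\in\Omega^*$, let $R_x\supset R$ be the $\cO$-span of $G(K)^x$. By 1.4 its elements are integral over $\cO$. So the group $G(K)\cap R_x^\times$ consists of elliptic elements, and by Proposition 3.5 it equals $G(K)^x$. Hence $\sG(\cO)\subset G(K)^{\Omega^*}$.

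By (M1), the split $\cO$-torus with generic fiber $S_1$ maps to $\sG$. Its weights in $R$ generate its character group, so this map is a closed immersion. By (M3), every torus of the special fiber lifts to a split $\cO$-torus, and so has dimension at most $\dim S_1$. \eop

If $T\subset G$ is a $k$-torus such that $T_K$ is a maximal $K$-split torus, we denote the corresponding apartment of $\cB(G/K)$ by $\cA_T$. It is $\Gamma$-stable. Its fixed point set $\cA_T^\Gamma$ is an affine subspace, directed by the $k$-rational cocharacters of $T$ modulo the central ones. So
$$\dim\cA_T^\Gamma\leqslant r:=\dim\cA,$$
with equality if and only if $T$ contains a maximal $k$-split torus. In that case $T$ is called {\it special}, as in [P2]. The proof of the next proposition follows [P2, \S2].
\medskip

\ni{\bf Proposition 4.3.} {\em {\rm(i)} Every nonempty bounded subset $\Omega$ of $Y$ which lies in an apartment lies in some $\cA_T^\Gamma$.

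{\rm(ii)} The torus $S$ is contained in a special torus.

{\rm(iii)} Every point of $Y$ lies in $\cA_T^\Gamma$ for some special $T$.}
\medskip

\ni{\it Proof.} (i) Take $S_1$ and an $\fo$-model $\sG$ as in Proposition 4.2. Lift a maximal $\kappa$-torus of the special fiber to an $\fo$-torus, and let $T$ be its generic fiber. Maximal tori of the special fiber are conjugate over $\kappa_s$ [CGP, Thm.\,C.2.3]. So by (M3), $T_K$ is conjugate to $S_1$ under $\sG(\cO)$. This group fixes $\Omega$ pointwise, so $\Omega\subset\cA_T$.

(ii) Apply (i) to $Z$ and a $\Gamma$-fixed point of $\cB(Z/K)$.

(iii) Let $x\in Y$. By (ii), some facet meets $Y$ in a convex set of dimension $r$. Choose an apartment containing this facet and $x$, and shrink that convex set towards $x$. It stays in $Y$, and it is eventually covered by the finitely many facets of the apartment whose closures contain $x$. One of these facets, say $F$, has $\dim(F\cap Y)\geqslant r$. Apply (i) to $F\cap Y$. The resulting torus $T$ is special, and $\cA_T$ contains $\overline F$. \eop

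\ni{\bf Proposition 4.4.} {\em The space $\cA_T^\Gamma$ is the same for all special $T\supset S$. It is stable under $N(k)$, and is $N(k)$-equivariantly isometric to $\cA$.}
\medskip

\ni{\it Proof.} Let $T,T'\supset S$ be special. The distance to $\cA_{T'}^\Gamma$ is a convex function on $\cA_T^\Gamma$. It is invariant under $S(k)$, which acts cocompactly, so it is bounded and hence equal to a constant $d$. Let $\Omega$ be a ball of $\cA_T^\Gamma$ contained in one facet. Let $y\in\cA_{T'}^\Gamma$ be at distance $d$ from the center of $\Omega$. No point of $\Omega$ is nearer to $y$ than the center is. But by Proposition 4.3(i), the $r$-dimensional ball $\Omega$ and the point $y$ lie in a Euclidean space of dimension $r$. So $d=0$, and $\cA_T^\Gamma=\cA_{T'}^\Gamma$.

It follows that $N(k)$ acts on this space by affine isometries with the natural linear parts. The scalar product of 3.2 over $K$ restricts to the one over $k$. Let $\tau$ be the translation induced by $z\in Z(k)$. Lemma 3.4 over $K$ gives $(\tau,\lambda)=-\omega(\chi_\lambda(z))=(\nu(z),\lambda)$ for all $\lambda\in\X_*(S)$. So $Z(k)$ acts through $\nu$, and the vanishing of ${\rm H}^1$ used in 1.3 gives the last assertion. \eop

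We fix a special $T\supset S$, and identify $\cA$ with $\cA_T^\Gamma\subset Y$.
\medskip

\ni{\bf Proposition 4.5.} {\em For the action on $Y$, the points of $\cA$ fixed by $u\in U_a(k)$ are those where $\psi_u\geqslant0$.}
\medskip

\ni{\it Proof.} Let $u\ne1$. The group $U_a(K)$ is the product of the root groups of $G_K$ for the roots which restrict to $a$ or $2a$. By Theorem 3.3(ii) over $K$, the fixed points of $u$ in $\cA$ form a half-space $\eta\geqslant0$, where $\eta$ is an affine function with gradient $a$. The same is true of $u'$ and $u''$, with gradient $-a$.

Choose a point $x$ of the hyperplane $\eta=0$ which lies on no wall of $\cA_T$ other than those containing this hyperplane. A small half-ball $\Omega$ about $x$ in $\{\eta\leqslant0\}$ then lies in the closure of a facet. Take $y=x-\varepsilon a^\vee\in\Omega$ with $\varepsilon>0$. By Proposition 4.3(i), $\Omega$ and $uy$ lie in a Euclidean subspace of $Y$ of dimension $r$. The points $y$ and $uy$ are distinct, and they are equidistant from each point of $\Omega\cap\{\eta=0\}$. So they are mirror images of each other, and $x$ is their midpoint.

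Therefore the path $\sigma$ given by
$$\sigma(-t)=x-ta^\vee,\qquad \sigma(t)=u(x-ta^\vee)\qquad(t\geqslant0)$$
is a local geodesic, and hence a geodesic. For large $t$, both $u'$ and $u''$ fix $x-ta^\vee$. So
$$u'\sigma(-t)=x-ta^\vee,\qquad u'\sigma(t)=m(u)(x-ta^\vee)=x+(t-\psi_u(x))a^\vee .$$
These two points are at distance $2t|a^\vee|$. Hence $\psi_u(x)=0$, and $\eta=\psi_u$. \eop

\ni{\bf Theorem 4.6.} {\em Let $G$ be a quasi-reductive group over a Henselian discretely valued field $k$. Then $Y=\cB(G/K)^\Gamma$ is a thick affine building, $G(k)$-equivariantly isometric to $\cB(G/k)$. Its apartments are the spaces $\cA_T^\Gamma$ for special $T$, and they correspond bijectively to the maximal $k$-split tori of $G$. Its facets are the sets $F\cap Y$, for $\Gamma$-stable facets $F$ of $\cB(G/K)$. The group $G(k)$ is transitive on the pairs formed by an apartment of $Y$ and a chamber in it.}
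\medskip

\ni{\it Proof.} Suppose that $x,x'\in\cA$ and that $gx=x'$ in $\cB(G/k)$. Then $g\in N(k)U_x$, so by Propositions 4.4 and 4.5 the same equality holds in $Y$. Hence the inclusion of $\cA$ extends to an equivariant map $\cB(G/k)\to Y$. It is isometric, because any two points lie in an apartment. It is onto by Propositions 4.3(iii) and 4.4 and the conjugacy of maximal $k$-split tori. In view of Theorem 3.3, only the description of the facets remains to be proved.

For $x\in\cA$, let $\widetilde U_{a,x}$ be the stabilizer of $x$ in $U_a(K)$. Its subgroup of $\Gamma$-invariants is $U_{a,x}$. Two points $x,y\in\cA$ lie in the same facet of $\cB(G/k)$ if and only if $U_{a,x}=U_{a,y}$ for all $a$. They lie in the same facet of $\cB(G/K)$ if and only if $\widetilde U_{a,x}=\widetilde U_{a,y}$ for all $a$, since the roots of $G_K$ which are trivial on $S$ vanish on $x-y$. So we must show that $U_{a,x}=U_{a,y}$ implies $\widetilde U_{a,x}=\widetilde U_{a,y}$.

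The groups $U_a/U_{2a}$ and $U_{2a}$ are vector groups on which $S$ acts by the scalars $a$ and $2a$ [CGP, Lemma 3.3.8]. Let $L_1(x)$ be the image of $\widetilde U_{a,x}$ in the first, and $L_2(x)$ its intersection with the second. For $t\in\cO^\times$, conjugation by an element $s\in S(\ofo)$ with $a(s)=t$ is a $K$-automorphism of $U_a$. If instead $a(s)^2=t$, it is a $K$-automorphism of $U_{2a}$. By (2) and Theorem 3.3(ii) over $K$, these automorphisms preserve the stabilizer of $x$. So $L_1(x)$ and $L_2(x)$ are $\Gamma$-stable $\cO$-modules.

By Galois descent for $\cO/\fo$, each $L_i(x)$ is spanned by its invariants, and ${\rm H}^1(\Gamma,L_2(x))=0$. So $L_1(x)$ is spanned by the image of $U_{a,x}$, and $L_2(x)$ by $U_{a,x}\cap U_{2a}(k)$. If $U_{a,x}=U_{a,y}$, it follows that $L_i(x)=L_i(y)$ for $i=1,2$. One of the groups $\widetilde U_{a,x}$, $\widetilde U_{a,y}$ contains the other, so they are equal. \eop
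\medskip

\ni{\bf 5. Parahoric group schemes}
\medskip

In this section $G$ is connected reductive. We work over $K$, so we take $k=K$ in the notation of \S\S1--3. The use of smoothening and dilatations to construct models follows Yu [Y]. A bar denotes a special fiber, and $\circ$ denotes the neutral component, which is affine [PY, \S3.5]. For the smooth subgroup schemes $P_\sG(\lambda)$, $U_\sG(\lambda)$ and $Z_\sG(\lambda)$ attached to a cocharacter $\lambda$, we refer to [CGP, \S2.1].
\medskip

\ni{\bf 5.1. The group schemes $\sG_\Omega$.} Let $\Omega\subset\cA$ be nonempty and bounded. Proposition 4.2 gives a smooth affine model $\sG^*$ with $\sG^*(\cO)=G(K)^{\Omega^*}$. This group is normal of finite index in $G(K)^\Omega$, which acts on $\sG^*$ by (M1). We glue the translates of $\sG^*$ by coset representatives along their generic fibers. The result is a smooth group scheme $\sG_\Omega$ of finite type with $\sG_\Omega(\cO)=G(K)^\Omega$. Its identity section is closed, since a $K$-point of $G$ outside $\sG^*(\cO)$ is closed in $\sG^*$. So $\sG_\Omega$ is separated. Being flat with affine generic fiber, it is then affine [PY, Prop.\,3.1].

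We have $\sG^\circ_\Omega=(\sG^*)^\circ$. Hence $\sG_\Omega^\circ=\sG_F^\circ$ if $\Omega$ lies in a facet $F$. Also $\sG^\circ_\Omega$ contains a closed torus $\sS$ extending $S$, whose special fiber is maximal. By (M1), $\sG_\Omega=\sG_{\overline\Omega}$, and for $\Omega'\subset\overline\Omega$ there is a homomorphism $\rho_{\Omega',\Omega}:\sG^\circ_\Omega\to\sG^\circ_{\Omega'}$ extending the identity of $G$. It is the identity on $\sS$. So, by the conjugacy of maximal tori, its reduction embeds every torus.

For any $\lambda\in\X_*(S)$, the closed subgroup scheme $U_{\sG_x}(\lambda)$ has connected fibers. Hence $U_x\subset\sG_x^\circ(\cO)$. It follows that the fixed point set of $\sG_F^\circ(\cO)$ is the closure of $F$.
\medskip

Now fix $x\in\cA$ and write $\sG=\sG_x^\circ$. Let $\mathscr R$ be the $\kappa_s$-unipotent radical of $\osG$. Let $\pi:\sG(\cO)\to(\osG/\mathscr R)(\kappa_s)$ be the natural homomorphism.
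\medskip

\ni{\bf Lemma 5.2.} {\em The kernel of $\pi$ fixes pointwise every facet of $\cA$ whose closure contains $x$.}
\medskip

\ni{\it Proof.} We first note that if $\psi_u(x)=0$, then $\pi(u)\ne1$. Indeed, $u'$ and $u''$ lie in $\sG(\cO)$, and $\pi(m(u))$ acts on the maximal torus by a reflection. If $\pi(u)$ were trivial, $\pi(m(u))$ would lie in a unipotent group normalized by this torus, and so would centralize it.

Let $\mu\in\X_*(S)$ be regular. Multiplication $U_\sG(-\mu)\times Z_\sG(\mu)\times U_\sG(\mu)\to\sG$ is an open immersion, and the corresponding map for $\mathscr R$ is an isomorphism [CGP, Props.\,2.1.8(3), 2.1.12(1)]. So any $g\in\ker\pi$ is a product $u^-zu^+$ whose three factors lie in $\ker\pi$. The element $z\in Z(K)$ fixes $x$, and hence all of $\cA$. By Theorem 3.3(ii), $u^+=\prod u_a$ with $u_a\in U_{a,x}$. The product map of the positive root groups of $\osG/\mathscr R$ is injective [CGP, Thm.\,3.3.11], so $\pi(u_a)=1$ for all $a$. By the first paragraph, $\psi_{u_a}(x)>0$. The same applies to $u^-$, and the lemma follows. \eop

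Let $F\subset\cA$ be a facet whose closure contains $x$. Choose $\lambda\in\X_*(S)$ and $\varepsilon>0$ with $y=x+\varepsilon\lambda\in F$. Let $Q=P_{\osG}(\lambda)\mathscr R$; it is a pseudo-parabolic subgroup of $\osG$.
\medskip

\ni{\bf Proposition 5.3.} {\em $\sG_F^\circ$ is the dilatation of $\sG$ along $Q$.}
\medskip

\ni{\it Proof.} The dilatation $\sD$ is a smooth affine model of $G$, and $\sD(\cO)$ is the inverse image of $Q(\kappa_s)$ in $\sG(\cO)$ [BLR, \S3.2]. Locally, $Q$ is cut out in $\osG$ by part of a system of \'etale coordinates, and $\sD$ is obtained by dividing these by a uniformizer. So $\overline\sD\to Q$ is a bundle of affine spaces. It is therefore surjective, with smooth connected unipotent kernel, and $\overline\sD$ is connected.

We claim that $\sD(\cO)$ is the stabilizer of $y$ in $\sG(\cO)$. Since $P_\sG(\lambda)$ and $P_{\osG}(\lambda)\cap\mathscr R=P_{\mathscr R}(\lambda)$ are smooth, $\sD(\cO)=P_\sG(\lambda)(\cO)\cdot\ker\pi$. The second factor fixes $y$ by Lemma 5.2. The group $P_G(\lambda)(K)$ is generated by $Z(K)$ and the $U_a(K)$ with $a(\lambda)\geqslant0$, so it fixes the point at infinity of the ray $x+t\lambda$. The first factor also fixes $x$, so it fixes the whole ray.

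Conversely, let $g\in\sG(\cO)$ fix $y$. By the Bruhat decomposition of $\osG(\kappa_s)$ [CGP, Thm.\,C.2.8] and (M3), we have $g\in\sD(\cO)\,n\,\sD(\cO)$ for some $n\in\sG(\cO)$ normalizing $\sS$. This $n$ fixes $x$ and $y$, so its image in $W$ fixes $\lambda$. Thus $n$ centralizes $\lambda$ and lies in $\sD(\cO)$. This proves the claim.

By the claim and (M1), the identity of $G$ extends to homomorphisms $\sG_F^\circ\to\sD$ and $\sD\to\sG_y$. As $\sD$ has connected fibers, the second factors through $\sG_y^\circ=\sG_F^\circ$. The two are mutually inverse. \eop

\ni{\bf Theorem 5.4.} {\em Bruhat-Tits theory, in the sense of {\rm[P2, 1.8, 1.9]}, is available over $K$ for every connected reductive group. In particular, if $F'$ is a face of a facet $F$, the following hold.

{\rm(1)} The kernel of $\overline\rho_{F',F}:\osG{}^\circ_F\to\osG{}^\circ_{F'}$ is smooth and unipotent.

{\rm(2)} Its image $\fp(F'/F)$ is a pseudo-parabolic $\kappa_s$-subgroup.

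{\rm(3)} Suppose that $F\subset\cA$, $x\in F'$ and $x+v\in F$. The roots of the maximal pseudo-reductive quotient of $\osG{}^\circ_{F'}$ which occur in the image of $\fp(F'/F)$ are those which are nonnegative on $v$.

{\rm(4)} The inverse image of $\fp(F'/F)(\kappa_s)$ in $\sG^\circ_{F'}(\cO)$ is $\sG^\circ_F(\cO)$.

{\rm(5)} The map $F\mapsto\fp(F'/F)$ is a bijection from the facets having $F'$ as a face onto the pseudo-parabolic $\kappa_s$-subgroups of $\osG{}^\circ_{F'}$. It turns the face relation into reverse inclusion.}
\medskip

\ni{\it Proof.} The requirements of [P2, 1.8] on the building and on the group schemes are provided by Theorem 3.3 and 5.1. The remaining requirements, those of [P2, 1.9], are (1)--(5).

We may assume that $F\subset\cA$ and $x\in F'$, so that $\sG=\sG^\circ_{F'}$. Proposition 5.3 and its proof give (1), (2) and (4), with $\fp(F'/F)=Q$. They also give (3) for rational directions $v$. The directions from $x$ into $F$ form a relatively open rational convex cone. A root which is nonnegative on all its rational points, or negative on all of them, has the same property on the whole cone. So (3) holds in general.

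Every pseudo-parabolic $\kappa_s$-subgroup of $\osG$ is conjugate under $\osG(\kappa_s)$ to $P_{\osG}(\lambda)\mathscr R$ for some $\lambda\in\X_*(S)$, and $\sG(\cO)\to\osG(\kappa_s)$ is onto. So the map in (5) is surjective. By (4), $\fp(F'/F_1)\subset\fp(F'/F_2)$ if and only if $\sG_{F_1}^\circ(\cO)\subset\sG_{F_2}^\circ(\cO)$. By 5.1 this holds if and only if $F_2$ is a face of $F_1$. This completes the proof of (5). \eop

\ni{\bf Remark 5.5.} The Galois action assumed in [P2, 1.13] is the one constructed in 4.1. So the standing hypotheses of [P2] hold for every connected reductive group over every Henselian discretely valued field.
\bigskip

\centerline{\bf References}
\medskip
{\parindent=0pt\parskip=3pt

[Bo] A.\,Borel, {\it Linear algebraic groups} (second edition). Springer-Verlag, New York (1991).

[BLR] S.\,Bosch, W.\,L\"utkebohmert and M.\,Raynaud, {\it N\'eron models}. Springer-Verlag, Heidelberg (1990).

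[BrT1] F.\,Bruhat and J.\,Tits, {\it Groupes r\'eductifs sur un corps local, I}. Publ.\,Math.\,IHES {\bf 41} (1972).

[BrT2] F.\,Bruhat and J.\,Tits, {\it Groupes r\'eductifs sur un corps local, II}. Publ.\,Math.\,IHES {\bf 60} (1984).

[CGP] B.\,Conrad, O.\,Gabber and G.\,Prasad, {\it Pseudo-reductive groups} (second edition). Cambridge U.\,Press (2015).

[HIL] A.\,H\'ebert, D.\,Izquierdo and B.\,Loisel, {\it $\Lambda$-buildings associated to quasi-split groups over $\Lambda$-valued fields}. arXiv:2001.01542.

[L] J.\,Louren\c co, {\it Th\'eorie de Bruhat-Tits pour les groupes quasi-r\'eductifs}. J.\,Inst.\,Math. Jussieu {\bf 21} (2022); arXiv:2001.05362.

[MSV] B.\,M\"uhlherr, K.\,Struyve and H.\,Van Maldeghem, {\it Descent of affine buildings, I. Large minimal angles}. Trans.\,AMS {\bf 366} (2014); arXiv:1201.4245.

[P1] G.\,Prasad, {\it Elementary proof of a theorem of Bruhat-Tits-Rousseau and of a theorem of Tits}. Bull.\,Soc.\,Math.\,France {\bf 110} (1982), 197--202.

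[P2] G.\,Prasad, {\it A new approach to unramified descent in Bruhat-Tits theory}. arXiv:1611.07430. (We follow the version in which the hypotheses over $K$ are numbered 1.8 and 1.9.)

[PY] G.\,Prasad and J.-K.\,Yu, {\it On quasi-reductive group schemes}. J.\,Alg.\,Geom.\,{\bf 15} (2006), 507--549.

[Rob] A.\,Robinson, {\it Complete theories}. North-Holland, Amsterdam (1956).

[R] M.\,Ronan, {\it Lectures on buildings}. University of Chicago Press (2009).

[Rou] G.\,Rousseau, {\it Immeubles des groupes r\'eductifs sur les corps locaux}. Th\`ese, Orsay (1977).

[Row] L.\,H.\,Rowen, {\it Polynomial identities in ring theory}. Academic Press, New York (1980).

[So] M.\,Solleveld, {\it Pseudo-reductive and quasi-reductive groups over non-archimedean local fields}. arXiv:1706.07644.

[St] K.\,Struyve, {\it Descent of affine buildings, II. Minimal angle $\pi/3$ and exceptional quadrangles}. Trans.\,AMS {\bf 366} (2014); arXiv:1201.4248.

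[T1] J.\,Tits, {\it Reductive groups over local fields}. Proc.\,Symp.\,Pure Math.\,{\bf 33}, Part I (1979), 29--69.

[T2] J.\,Tits, {\it Immeubles de type affine}. Lecture Notes in Math.\,{\bf 1181}, Springer-Verlag (1986), 159--190.

[TW] J.\,Tits and R.\,Weiss, {\it Moufang polygons}. Springer-Verlag, Berlin (2002).

[Y] J.-K.\,Yu, {\it Smooth models associated to concave functions in Bruhat-Tits theory}. Panoramas et Synth\`eses {\bf 47}, Soc.\,Math.\,France.

[Z] A.\,Zidani, {\it Arithm\'etique des sous-groupes de Bruhat-Tits sur un anneau de valuation discr\`ete hens\'elien}. arXiv:2509.17929.
\par}
\end{document}
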